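\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\oG}{\overline{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\AAut}{AAut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title{Open subgroups of locally branch groups:\\ trees and full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
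\maketitle

\begin{abstract}
We study the locally compact groups that are locally isomorphic to a profinite branch group. We prove that a simple group of this kind either acts on a locally finite tree, $2$-transitively on its ends, or contains its alternating full group and is thus of Neretin type. More generally, the action of every open subgroup splits into an equicontinuous piece and finitely many pieces of these two kinds.

The main tool is a dichotomy for groups of almost automorphisms of a rooted tree that contain a branch group. As an application, we determine the primitive open subgroups of Neretin's groups up to finite index. It follows that only countably many simple groups are locally isomorphic to the automorphism group of a given regular tree.
\end{abstract}

\section{Introduction}

A profinite branch group is a closed level-transitive group of automorphisms of a locally finite rooted tree in which, for each level, the elements supported below a single vertex of that level generate an open subgroup. These groups form one of the two families of just infinite profinite groups \cite{Wil00}. We call a totally disconnected locally compact (t.d.l.c.) group \emph{locally branch} if it is locally isomorphic to a profinite branch group.

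Simple locally branch groups have come from two sources. The first is the theory of groups acting on trees. It provides the universal groups of Burger and Mozes with $2$-transitive local action \cite{BM00} and their non-closed relatives due to Le Boudec \cite{LB16}. The second is cutting and pasting on the Cantor set. It provides Neretin's groups \cite{Kap99} and the groups of \cite{BEW11,CDM11,Led19}.

The open subgroups of a simple t.d.l.c.\ group often reveal its geometry. Caprace and Marquis \cite{CM13} showed that they have finite index in parabolic subgroups for Kac--Moody groups over finite fields, and De Medts and Silva \cite{DMS19} did the same for automorphism groups of right-angled buildings. In both cases the building is given in advance. Starting instead from local information, Garrido and Reid \cite{GR25} proved that every compactly generated simple locally decomposable group is an open subgroup of an alternating full group. Caprace, Marquis and Reid \cite{CMR24} produced actions on trees when certain stabilizers are compact. These results leave open which groups lie between the two extremes.

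\medskip

In this paper we show that, for locally branch groups, nothing lies between them. Let $G$ be a group of homeomorphisms of a Cantor space $X$. It is of \emph{tree type} if $X$ is the boundary of a locally finite tree on which $G$ acts, with closure $2$-transitive on $X$. It is of \emph{full type} if it contains Nekrashevych's alternating full group $\A(G^0)$ of a canonical minimal normal-in-$G$ group of homeomorphisms $G^0$, where ``minimal'' refers to the action. We write $\F(G)$ for the topological full group. See Definition~\ref{def:types} for details.

\begin{mainthm}
Let $G$ be a locally branch group with trivial quasi-centre. Then $G$ has a faithful continuous action on a Cantor space $X$ with the following properties.
\begin{enumerate}[\rm (i)]
\item Let $H$ be an open subgroup of $G$. Then $X$ is a disjoint union of clopen sets $X_0,X_1,\dots,X_m$, where $H$ is equicontinuous on the (possibly empty) invariant set $X_0$ and permutes $X_1,\dots,X_m$. For each $i\ge1$, the stabilizer of $X_i$ in $H$ induces on $X_i$ a group of tree type or of full type.
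\item If $G$ is topologically simple, then exactly one of the following holds.
\begin{enumerate}[\rm (a)]
\item $X$ is the boundary of a locally finite tree on which $G$ acts continuously, and $G$ is $2$-transitive on $X$.
\item $\A(G)\le G\le\F(G)$ and $\A(G)$ is dense in $G$. If $G$ is compactly generated, then $G=\A(G)$.
\end{enumerate}
\end{enumerate}
\end{mainthm}

The quasi-centre is automatically trivial when $G$ is topologically simple. No compact generation is needed for the dichotomy, and the classification of finite simple groups is not used.

Our first tool is the notion of \emph{linked points}. Two points are linked if they can be mixed by elements supported arbitrarily close to them. A single linked pair forces a primitive group to be of full type.

The second tool is a canonical rooted tree, defined by the measure of supports, on which a locally branch group acts by almost automorphisms. It reduces the Main Theorem to Theorem~\ref{th:dichotomy}. That theorem involves no group topology, and it applies to every primitive group of almost automorphisms containing a branch group, for instance to subgroups of R\"over's group \cite{Rov02} containing the Grigorchuk group. Its shape recalls the classification of infinite primitive Jordan groups by Adeleke and Macpherson \cite{AM96}, although we neither assume Jordan sets nor use that classification.

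We do not classify the individual groups within each type, except in Neretin's groups. The theorem does not cover one-ended right-angled buildings, whose automorphism groups are not locally decomposable \cite{Cap14}.

\paragraph*{Outline of the paper.}
Section~\ref{se:rubin} deals with groups having many elements of small support, and shows that linked points produce the alternating full group. In Section~\ref{se:aaut} we study almost automorphisms and prove Theorem~\ref{th:dichotomy}. In Section~\ref{se:branch} we construct the canonical tree and deduce the Main Theorem.

Section~\ref{se:appl} contains two applications. The first describes the open subgroups of Neretin's groups and the simple groups locally isomorphic to the automorphism group of a regular tree. The second shows that a Noetherian simple locally branch group acts on a tree.

\section{Rubin groups}\label{se:rubin}

Throughout, $X$ is a Cantor space and partitions of $X$ are finite and clopen. We give $\Homeo(X)$ the topology of uniform convergence, in which stabilizers of clopen sets are open. For $G\le\Homeo(X)$ and a clopen set $\alpha$, we write $G_\alpha$ for the \emph{rigid stabilizer} of $\alpha$, that is, the pointwise fixator of $X\setminus\alpha$.

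\subsection{Preliminaries}

\begin{defn}
Let $G\le\Homeo(X)$.
\begin{enumerate}[(i)]
\item $G$ is a \emph{Rubin group} if, for every clopen $\alpha$ and every $x\in\alpha$, the closure of $G_\alpha x$ is a neighbourhood of $x$.
\item $G$ is \emph{equicontinuous} if every clopen set has a finite orbit. Equivalently, $G$ has compact closure in $\Homeo(X)$.
\item $G$ is \emph{primitive} if no clopen set other than $\emptyset$ and $X$ has a finite orbit.
\item A \emph{block} is a non-empty closed set whose translates are pairwise equal or disjoint.
\end{enumerate}
\end{defn}

\begin{obs}\label{obs}
Let $G$ be a Rubin group.
\begin{enumerate}[(i)]
\item If $y\in\overline{G_\alpha x}$, then this closure contains a neighbourhood of $y$, and hence $x\in\overline{G_\alpha y}$. So the orbit closures of $G_\alpha$ form a finite clopen partition of $\alpha$. We call them the \emph{components} of $\alpha$. In particular, a primitive Rubin group acts minimally.
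\item Every overgroup of $G$ is Rubin, and so is every subgroup containing $G_\alpha$ for all cells $\alpha$ of a partition.
\item The centralizer of $G$ in $\Homeo(X)$ is trivial. Indeed, if $z\alpha\cap\alpha=\emptyset$, then $z$ commutes with no non-trivial element of $G_\alpha$.
\end{enumerate}
\end{obs}

\begin{lem}\label{le:block}
Let $G$ be Rubin and let $\Pa$ be a partition. A block that is not contained in a cell of $\Pa$ is a union of components of cells of $\Pa$. Hence there are only finitely many such blocks, and every block with more than one point is open.
\end{lem}
\begin{proof}
For each $\alpha\in\Pa$, the group $G_\alpha$ fixes a point of the block and therefore preserves it.
\end{proof}

\begin{lem}\label{le:pieces}
Let $G$ be Rubin. Then $X$ is a disjoint union of clopen sets $X_0,\dots,X_m$ such that $G$ is equicontinuous on the invariant set $X_0$ and permutes $X_1,\dots,X_m$, and the stabilizer of $X_i$ is primitive on $X_i$ for $i\ge1$.
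\end{lem}
\begin{proof}
Call two points equivalent if no clopen set with finite orbit separates them. The classes are blocks, so they are singletons or open. Let $Y$ be a component of $X$. If $Y$ contains an open class, then finitely many translates of that class cover $Y$. Otherwise the clopen sets with finite orbit separate the points of $Y$. Since they form a Boolean algebra, $G$ is then equicontinuous on $Y$.

Let $X_1,\dots,X_m$ be the open classes and let $X_0$ be the rest. The stabilizer of $X_i$ has finite index in $G$, so it is primitive on $X_i$ by the definition of the classes.
\end{proof}

\begin{lem}\label{le:normal}
A normal Rubin subgroup $N$ of a primitive group $G$ is primitive.
\end{lem}
\begin{proof}
The group $G$ permutes the components of $X$ for $N$, so $N$ acts minimally. It also permutes the open classes of the previous proof. Hence $N$ is primitive or equicontinuous.

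Suppose that $N$ is equicontinuous. Then it has a proper clopen block, say with $n$ translates. Choose an $N$-invariant partition with more than $n$ cells. No block with exactly $n$ translates lies in a cell, so there are only finitely many of them by Lemma~\ref{le:block}. They are permuted by $G$, a contradiction.
\end{proof}

\subsection{Linked points}

\begin{defn}\label{def:types}
Let $G\le\Homeo(X)$.
\begin{enumerate}[(i)]
\item Let $\delta$ be clopen and let $g_0,g_1,g_2\in G$ be such that the sets $g_i\delta$ are disjoint. The \emph{$3$-cycle} $[g_0,g_1,g_2]_\delta$ maps $g_0u\mapsto g_1u\mapsto g_2u\mapsto g_0u$ for $u\in\delta$ and fixes all other points. These $3$-cycles generate the \emph{alternating full group} $\A(G)$ of \cite{Nek19}. The \emph{full group} $\F(G)$ consists of the homeomorphisms that agree locally with elements of $G$.
\item Let $G^0$ be the normal subgroup generated by all $G_\alpha$ with $\alpha\ne X$. We say that $G$ is of \emph{full type} if $G^0$ acts minimally and $\A(G^0)\le G$.
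\item We say that $G$ is of \emph{tree type} if $X$ is equivariantly homeomorphic to $\partial\T$, where $\T$ is a locally finite tree with all valencies at least $3$ on which $G$ acts by automorphisms, and the closure of $G$ is $2$-transitive on $\partial\T$.
\item If $G$ is Rubin, two distinct points are \emph{linked} if they lie in the same component of every clopen set containing both.
\end{enumerate}
\end{defn}

\begin{lem}\label{le:linked}
Let $G$ be a primitive Rubin group with a pair of linked points. Then $G_\alpha$ acts minimally, and even primitively, on every non-empty clopen set $\alpha$.
\end{lem}
\begin{proof}
Write $x\sim y$ if $x$ and $y$ are equal or linked. We check transitivity. Let $x\sim z\sim y$ with $x,y,z$ distinct, and let $\alpha\ni x,y$ be clopen. Choose a clopen set $\alpha'$ containing $y$ and $z$ but not $x$. Since $z\sim y$, some $f\in G_{\alpha'}$ moves $z$ into the component of $y$ in $\alpha$. As $fx=x$, we have $x\sim fz$. So $x$ and $y$ lie in the same component of $\alpha$.

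The classes of $\sim$ are closed, because components are open, and so they are blocks. One of them has two points and is therefore open. By minimality it has a finite orbit, so it is $X$. Thus every $G_\alpha$ is minimal on $\alpha$.

If $E\subsetneq\alpha$ were a clopen block for $G_\alpha$, we could choose a clopen $\alpha'\subset\alpha$ meeting both $E$ and $\alpha\setminus E$ and not containing $E$. Then $G_{\alpha'}$ would preserve $E$, contradicting its minimality on $\alpha'$.
\end{proof}

The next proof starts from Bochert's classical commutator identity. Related ways of producing full groups from elements of small support appear in \cite{Nek19,BEH24}.

\begin{prop}\label{pr:full}
A primitive Rubin group with a pair of linked points is of full type.
\end{prop}
\begin{proof}
By Lemma~\ref{le:linked}, every $G_\alpha$ is minimal on $\alpha$. In particular, $G^0$ acts minimally.

\emph{Step 1.} Suppose that $k\in G_\alpha$ and $h\in G_{\alpha'}$, and that $\delta=\alpha\cap\alpha'$ satisfies
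\begin{equation}\label{eq:thin}
k\delta\cap\alpha'=\emptyset=h\delta\cap\alpha. \tag{$*$}
\end{equation}
Let $\tau$ be the involution exchanging $u$ and $ku$ for $u\in\delta$. It agrees with $k$ on $\alpha'$, so $khk^{-1}h^{-1}=\tau\cdot h\tau h^{-1}$. The second factor exchanges $hu$ and $ku$. Hence $[1,k,h]_\delta\in G$.

\emph{Step 2.} Let $k\in G_\alpha$ with $\alpha\neq X$, and let $\varepsilon\subset\alpha$ be a clopen neighbourhood of a point $x$ with $k\varepsilon\cap\varepsilon=\emptyset$. We find $h$ and $\alpha'$ satisfying \eqref{eq:thin} with $x\in\delta\subset\varepsilon$.

Put $\alpha_0=X\setminus\alpha$. Choose $h_0\in G_{\alpha_0}$ and a non-empty clopen $\varepsilon_0\subset\alpha_0$ with $h_0\varepsilon_0\cap\varepsilon_0=\emptyset$. By minimality there is $f\in G_{\varepsilon\cup\varepsilon_0}$ with $x\in f\varepsilon_0$. Put $h=fh_0f^{-1}$ and $\alpha'=f\alpha_0$. Then $\delta=\varepsilon\cap f\varepsilon_0$. Moreover $k\delta\subset\alpha\setminus\varepsilon$ and $h\delta\subset h_0\varepsilon_0\subset\alpha_0$, so \eqref{eq:thin} holds.

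\emph{Step 3.} Fix $x\in X$. Applying Steps 1 and 2 with a small $\varepsilon$, we get a $3$-cycle $c=[1,c,c^2]_\gamma\in G$ with $x\in\gamma$ whose support is not $X$. We claim that $c_{\gamma'}:=[1,c,c^2]_{\gamma'}$ lies in $G$ for every clopen $\gamma'\subset\gamma$.

Apply Step 2 to $k=c$ and its support. This gives a family of clopen sets $\delta$ forming a basis of $\gamma$, each with an element $h$. Suppose that $c_{\gamma'}\in G$ and put $\delta'=\delta\cap\gamma'$. Step 1, applied to $c_{\gamma'}$ and $h$, gives $[1,c,h]_{\delta'}\in G$. Its conjugate by $c_{\gamma'}$ is $[c,c^2,h]_{\delta'}$. These two elements generate a copy of $\Alt(4)$ containing $c_{\delta'}$. So $G$ contains $c_{\gamma'\cap\delta}$ and $c_{\gamma'\setminus\delta}$.

Every clopen subset of $\gamma$ is a disjoint union of finitely many sets $\delta_j\setminus(\delta_1\cup\dots\cup\delta_{j-1})$, with the $\delta_i$ in the basis. The claim follows.

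\emph{Step 4.} Let $F$ be finite, let $g\in G^0$, and suppose that $y,gy\notin F$. We show that some element of $G^0$ agrees with $g$ near $y$ and is trivial near $F$.

Moving one point at a time, we can send $F$ into any non-empty open set by an element $f\in G^0$ that is trivial near $y$ and $gy$. Conjugation by $f^{-1}$ turns a solution for $fF$ into a solution for $F$. If $g\in G_\alpha$ with $\alpha\ne X$, move $F$ outside $\alpha$; then $g$ itself is a solution. In general, write $g=k_r\cdots k_1$ with factors of this kind. Move $F$ off the points $k_i\cdots k_1y$ and multiply solutions for the factors.

\emph{Step 5.} Consider triples $(g_0,g_1,g_2)$ in $G^0$ for which the points $g_ix$ are distinct. Call such a triple good if $[g_0,g_1,g_2]_\delta\in G$ for all clopen subsets $\delta$ of some neighbourhood of $x$. This depends only on the germs at $x$ and is preserved by left multiplication by $G^0$. A good triple exists by Step 3. By Step 4, we may replace one entry of a good triple by any element of $G^0$, as long as the three points remain distinct. Since orbits are infinite, all triples are good.

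As $x$ was arbitrary, compactness shows that every $3$-cycle of $G^0$ is a product of $3$-cycles lying in $G$.
\end{proof}

\section{Groups of almost automorphisms}\label{se:aaut}

We first collect the dynamical properties of almost automorphisms. We then look for linked points, and we construct a tree when there are none.

\subsection{Contractions}

\begin{defn}
\begin{enumerate}[(i)]
\item A \emph{ball structure} $\B$ on $X$ is the set of cells of a sequence of partitions that refine each other successively and separate points. Its members are called \emph{balls}. They are the vertices of a locally finite rooted forest with boundary $X$. In particular, a ball lies in only finitely many other balls.
\item A homeomorphism $g$ is \emph{regular} on a ball $B$ if it maps the balls contained in $B$ bijectively onto the balls contained in $gB$. The group $\Aut(\B)$ consists of the homeomorphisms that are regular on all balls. The group $\AAut(\B)$ of \emph{almost automorphisms} consists of those that are regular on all but finitely many balls.
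\item We call $g$ a \emph{contraction} if it is regular on a ball $B$ with $gB\subsetneq B$. The balls $g^nB$ then shrink to a fixed point, which we call \emph{attracting}.
\end{enumerate}
\end{defn}

\begin{quote}
For the rest of this section, $K\le\Aut(\B)$ is a Rubin group and $K\le G\le\AAut(\B)$.
\end{quote}

The balls contained in a non-empty clopen set $\beta$ form a ball structure on $\beta$. So this assumption passes to the actions on $\beta$ of $G_\beta$ and of the stabilizer of $\beta$, with $K_\beta$ in place of $K$.

The next two lemmas are versions of known facts; see \cite{LBW19,GL21,Gil24}. We give proofs in the form that we need. For a finite symmetric set $S\subset\AAut(\B)$, call a ball \emph{singular} if some element of $S$ is not regular on it. There are finitely many singular balls, and sub-balls of non-singular balls are non-singular.

\begin{lem}\label{le:elliptic}
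Let $S\subset G$ be finite and symmetric. If $H=\langle K,S\rangle$ contains no contraction, then $H$ is equicontinuous.
\end{lem}
\begin{proof}
Let $m$ be the number of singular balls and let $B_0\subsetneq\dots\subsetneq B_m$ be balls. Suppose that some $H$-translate of $B_0$ is not a non-singular ball. Applying suitable letters from $K\cup S$ one by one, we then reach a singular ball from $B_0$. Each $B_i$ reaches a singular ball at the same time or earlier. So for each $i$ there is $w_i\in H$ that is regular on $B_i$, with $w_iB_i$ singular. We have $w_iB_i=w_jB_j$ for some $i<j$, and then $w_i^{-1}w_j$ is a contraction. This is excluded.

Hence the set of balls all of whose translates are non-singular balls is cofinite in $\B$. The group $H$ acts on it by automorphisms of a locally finite rooted forest, so with finite orbits. Every clopen set is a finite union of these balls.
\end{proof}

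\begin{lem}\label{le:dynamics}
Every almost automorphism has a positive power $g$ for which there are disjoint finite sets $F^+,F^-$ and an invariant clopen set $E$, disjoint from $F=F^+\cup F^-$, with the following properties.
\begin{enumerate}[\rm (i)]
\item $F^+$ and $F^-$ are the sets of attracting fixed points of $g$ and $g^{-1}$.
\item Every clopen subset of $E$ has a finite $\langle g\rangle$-orbit.
\item If $Q\subset X\setminus(E\cup F)$ is compact, then each neighbourhood of $F^{\pm}$ contains $g^{\pm n}Q$ for all large $n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g$ be the given element and put $S=\{g,g^{-1}\}$. Call a ball $B$ \emph{stable} if all $g^nB$, $n\in\Z$, are non-singular balls. Two iterates of a stable ball cannot be strictly nested, as this would give an infinite increasing chain of balls. So a stable ball is either periodic or wandering (its iterates are pairwise disjoint), and its sub-balls are of the same kind. Let $E$ and $W$ be the unions of the stable balls of these two kinds. They are disjoint, open and invariant.

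Let $z\notin E\cup W$. Each ball containing $z$ is mapped regularly onto a singular ball by a power of $g$. So there are balls $B_1\supsetneq B_2\supsetneq\cdots$ around $z$ with the same singular image. For each $i\ge2$, some power $h_i$ of $g$ therefore maps $B_1$ regularly onto $B_i$. The exponents have the same sign, since every product of the $h_i$ maps $B_1$ properly into itself. Hence the $h_i$ have a common attracting point in $B_1$, which must be $z$. The other points of $B_1$ have $h_2$-wandering neighbourhoods. They are thus neither periodic nor in $E$, so they lie in $W$.

It follows that $F=X\setminus(E\cup W)$ is finite and that $E$ is clopen. Pass to a power of $g$ for which (i) holds. Then (ii) is clear.

For (iii), let $A$ be a wandering stable ball. If $A'$ is another one, then only finitely many iterates of $A$ contain $A'$, and at most one is contained in $A'$. So a compact subset of $W$ meets only finitely many iterates of $A$. Choose small disjoint balls $B_z$ around the points $z\in F$, and apply this to
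\[ \Bigl(W\setminus\bigcup_{z\in F}B_z\Bigr)\cup\bigcup_{z\in F^-}(B_z\setminus g^{-1}B_z). \]
For $z\in F^-$, the forward orbit of every point of $B_z\setminus\{z\}$ enters this compact set. Hence $g^nA\subset\bigcup_{z\in F^+}B_z$ for large $n$. Now cover $Q$ by finitely many such balls $A$. The statement for $g^{-1}$ is symmetric.
\end{proof}

The following argument, which collapses a closed set in several rounds, is close to one in \cite{Gil24}.

\begin{lem}\label{le:proximal}
Suppose that $G$ is primitive and contains a contraction. Then every proper clopen set can be mapped by $G$ into every non-empty open set.
\end{lem}
\begin{proof}
For closed sets, write $Q\preceq Q'$ if every neighbourhood of $Q'$ contains a translate of $Q$. This relation is transitive.

Suppose that the closure $R$ of the orbit of a pair $(x,y)$ misses the diagonal of $X^2$. Using rigid stabilizers of disjoint neighbourhoods of the two coordinates, we see that $R$ is open. So $R$ has only finitely many slices $\{v\mid(u,v)\in R\}$. They are permuted by $G$, and the slice at $x$ is a proper non-empty clopen set. This contradicts primitivity. By induction and minimality, we conclude that $Q\preceq\{z\}$ for every finite set $Q$ and every point $z$.

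Let $g$ be a contraction as in Lemma~\ref{le:dynamics}, so that $E\ne X$. By minimality, there are conjugates $g_1,\dots,g_r$ of $g$ whose sets $E_i$ have empty intersection. Conjugating $g_i$ by an element supported outside $E_i$, we can make the finite sets $F_i$ pairwise disjoint. Let $F$ be their union.

If a closed set $Q$ misses $F_i$, then $Q\preceq(Q\cap E_i)\cup F_i$ by parts (ii) and (iii) of Lemma~\ref{le:dynamics}. Applying this for $i=1,\dots,r$ in turn gives $Q\preceq F$ for every closed $Q$ disjoint from $F$. Finally, every proper clopen set has a translate disjoint from $F$, because $F$ can be moved into its complement.
\end{proof}

\subsection{Finding linked points}

We use Bochert's theorem: in a $2$-transitive group of degree $n$ that does not contain the alternating group, every non-trivial element moves at least $n/8$ points (\cite{Boc92}; see \cite[Section~5.4]{DM96}). The sets $D(u,v)$ below are borrowed from Babai \cite{Bab81}.

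\begin{prop}\label{pr:nocontraction}
If $G$ is primitive and contains no contraction, then any two distinct points are linked.
\end{prop}
\begin{proof}
Since $X$ has finitely many components for $K$, some $H_0=\langle K,S_0\rangle$ with $S_0\subset G$ finite acts minimally. By Lemma~\ref{le:elliptic}, every $H=\langle K,S\rangle$ with $S_0\subset S\subset G$ finite is minimal and equicontinuous. So it has a unique invariant probability measure $\mu$, which does not depend on $S$. This measure has full support and no atoms.

Let $\Pa\ne\{X\}$ be a partition. By Lemma~\ref{le:block}, only finitely many proper blocks of $H_0$ fail to lie in a cell of $\Pa$. None of them is a block of $G$. So we can choose $S$ such that every proper block of $H$ lies in a cell of $\Pa$. Take a proper clopen block of $H$ with as few translates as possible. These translates form a partition $\Omega$ refining $\Pa$, on which $H$ acts as a finite primitive group. Each cell has measure $1/n$, where $n=|\Omega|$.

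Now let $x\ne y$ lie in a clopen set $\alpha$. Choose disjoint clopen neighbourhoods $\alpha_x,\alpha_y$ inside their components in $\alpha$. Let $c\le1/2$ be the least measure of a $K$-component of $\alpha_x$ or of $X\setminus\alpha_x$. Choose a non-empty clopen set $\delta$ with
\[ \mu(\delta)<\min\{c^3/3,\ \mu(\alpha_x),\ \mu(\alpha_y)\}, \]
and a non-trivial $k\in K_\delta$. Take $\Pa$ so fine that $\delta$, $\alpha_y$ and the above $K$-components are unions of cells, and so that $k$ moves some cell of $\Pa$ off itself. Then $k$ moves a cell $u_0$ of $\Omega$.

We claim that $H$ is $2$-transitive on $\Omega$. Every non-diagonal orbit $\Gamma\subset\Omega^2$ defines a connected graph, by primitivity. So it contains a pair $(u,v)$ separated by $\alpha_x$. The rigid stabilizer in $K$ of the side containing $v$ fixes $u$, and the orbit of $v$ under it has at least $cn$ cells. Thus $\Gamma$ has valency at least $cn$. The neighbourhoods of every third vertex on a shortest path are disjoint, so the undirected graph has diameter less than $3/c$.

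Let $D(u,v)$ be the set of $w\in\Omega$ such that $(w,u)$ and $(w,v)$ lie in different orbits. The function $|D|$ is $H$-invariant and symmetric, and satisfies the triangle inequality. All cells of $D(u_0,ku_0)$ lie in $\delta$. Using the orbit of $(u_0,ku_0)$, we obtain
\[ |D(u,v)|\le 3\mu(\delta)n/c<c^2n\qquad\text{for all }u,v. \]
If there were two non-diagonal orbits, there would be at least $n(cn)^2$ triples $(w,u,v)$ with $w\in D(u,v)$. This contradicts the bound and proves the claim.

Since $k$ moves fewer than $n/24$ cells, $H$ induces at least $\Alt(\Omega)$ by Bochert's theorem. So some $f\in H$ sends $u_0$ into $\alpha_x$ and all other cells in $\delta$ into $\alpha_y$. Then $fkf^{-1}\in G_\alpha$ maps $fu_0\subset\alpha_x$ into $\alpha_y$. Hence $x$ and $y$ lie in the same component of $\alpha$.
\end{proof}

\begin{prop}\label{pr:large}
Suppose that $G$ is primitive and that the stabilizer of some proper non-empty clopen set is not equicontinuous. Then $G$ has a pair of linked points.
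\end{prop}
\begin{proof}
This stabilizer is a Rubin group. By Lemma~\ref{le:pieces}, there is a proper non-empty clopen set $\beta$ on which the stabilizer of $\beta$ in $G$ is primitive. By Lemma~\ref{le:normal}, $G_\beta$ is primitive on $\beta$. If $G_\beta$ contains no contraction, then Proposition~\ref{pr:nocontraction} gives points of $\beta$ that are linked for $G_\beta$, and hence for $G$. We may therefore assume that Lemma~\ref{le:proximal} applies to $G_\beta$.

Suppose that any two translates of $\beta$ are nested or disjoint. Finitely many translates cover $X$, and the maximal ones among them form a partition. Every translate lies in a cell of this partition or is a union of cells. So the maximal translates of $\beta$ form a finite non-empty invariant family, contradicting primitivity.

Hence there is a translate $\beta'$ that meets $\beta$, together with points $x\in\beta\setminus\beta'$ and $y\in\beta'\setminus\beta$. Let $\alpha\ni x,y$ be clopen. Choose clopen neighbourhoods $\alpha_x\subset\beta\setminus\beta'$ and $\alpha_y\subset\beta'\setminus\beta$ inside the components of $x$ and $y$ in $\alpha$. By Lemma~\ref{le:proximal}, there are $f\in G_\beta$ and $f'\in G_{\beta'}$ with
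\[ f(\beta\cap\beta')\subset\alpha_x\quad\text{and}\quad f'(\beta'\setminus\beta)\subset\alpha_y. \]
The set $\beta''=f'f\beta'$ lies in $\alpha_x\cup\alpha_y$ and meets both. Since $G_{\beta''}\le G_\alpha$ is minimal on $\beta''$, the two components coincide.
\end{proof}

\subsection{Finding a tree}

We will use the following result of Carette and Dreesen, whose proof relies on \cite[Theorem~8.1]{CCMT15}. We state only the case of a Cantor space.

\begin{thm}[{\cite[Theorem~D]{CD14}}]\label{th:CD}
Let $L$ be a non-compact, $\sigma$-compact, locally compact group acting continuously, faithfully and transitively on $X$. Suppose that the action on triples of distinct points is proper. Then $L$ is a closed group of automorphisms of a locally finite tree whose boundary is equivariantly homeomorphic to $X$, and $L$ is $2$-transitive on $X$.
\end{thm}

\begin{prop}\label{pr:tree}
Suppose that $G$ is primitive and that the stabilizer of every proper non-empty clopen set is equicontinuous. Then $G$ is of tree type.
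\end{prop}
\begin{proof}
In the closure $\oG$ of $G$ in $\Homeo(X)$, these stabilizers are compact and open. So $\oG$ is a second countable locally compact group, and it is not compact. Its orbits on $X$ are open, because rigid stabilizers of proper clopen sets are compact. Hence it is transitive. By Proposition~\ref{pr:nocontraction} and Lemma~\ref{le:linked}, $G$ contains a contraction $g$. We take $g$ as in Lemma~\ref{le:dynamics} and fix $y\in F^+$.

Let $B\ni y$ be a ball contracted by $g$ to $y$. We claim that $\bigcup_ng^{-n}B$ is dense. Otherwise it lies in a proper clopen set $\alpha$. Choose $k\in G_B$ moving $y$, and then $B'=g^iB$ so small that $kB'$ lies in one of the sets $g^jB\setminus g^{j+1}B$. For $n\ge0$, the element $g^{-n}kg^n\in G_\alpha$ maps $B'$ into $g^{-n}kB'$. These sets are pairwise disjoint, which contradicts the equicontinuity of $G_\alpha$.

The claim gives $E=\emptyset$ and $F^+=\{y\}$. The set $F^-$ is non-empty by Lemma~\ref{le:dynamics}(iii), and the same argument for $g^{-1}$ gives $F^-=\{x\}$ for some $x$. So the clopen sets $\alpha_n=X\setminus g^nB$, $n\in\Z$, increase with $n$, have union $X\setminus\{y\}$, and have intersection $\{x\}$.

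Let $H_y=\bigcup_n\oG_{\alpha_n}$ be the group of elements of $\oG$ that are trivial near $y$. We construct a compact open block for $H_y$. The equicontinuous group $\oG_{\alpha_0}$ has arbitrarily small clopen blocks $C\ni x$. Given such a block, let $n$ be maximal with $C\subset\alpha_{-n}$; this integer tends to infinity as $C$ shrinks. Then $g^nC$ is a block for $\oG_{\alpha_n}$. It lies in $\alpha_0$ and meets both $\alpha_{-1}$ and $\alpha_0\setminus\alpha_{-1}$. As in Lemma~\ref{le:block}, it is a union of components of these two sets. Hence one clopen set $C'\ni x$ occurs for infinitely many $n$, and $C'$ is a block for $H_y$.

Since $g$ normalizes $H_y$, all the sets $g^nC'$ are blocks for $H_y$. Every compact subset of $X\setminus\{y\}$ lies in one of them. So for distinct $u,v\ne y$ we can form the intersection $C_y(u,v)$ of all compact $H_y$-blocks in $X\setminus\{y\}$ containing $u$ and $v$. This is a block with at least two points, so it is open by the argument of Lemma~\ref{le:block}.

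By transitivity, $C_y(u,v)$ is defined for every triple of distinct points. It is a proper non-empty clopen set, and it depends equivariantly on the triple. It is also locally constant in the triple. Indeed, rigid stabilizers of small neighbourhoods of $u$, $v$ and $y$ preserve $C_y(u,v)$, and together they move $(u,v,y)$ over a neighbourhood.

A compact set $Q$ of triples thus gives only finitely many sets $C_1,\dots,C_r$. Every $h\in\oG$ with $hQ\cap Q\ne\emptyset$ maps some $C_i$ to some $C_j$, and so lies in a fixed compact set. The action on triples is therefore proper, and Theorem~\ref{th:CD} applies. We may pass to the subtree spanned by the ends and suppress the vertices of valency $2$.
\end{proof}

\begin{thm}\label{th:dichotomy}
Let $K\le\Aut(\B)$ be a Rubin group and let $K\le G\le\AAut(\B)$. If $G$ is primitive, then it is either of tree type or of full type, and not both.
\end{thm}
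\begin{proof}
One of the two cases holds by Propositions~\ref{pr:full}, \ref{pr:large} and~\ref{pr:tree}. Let $\alpha$ be a proper non-empty clopen set. In the tree case, $G_\alpha$ fixes three ends and hence a vertex, so it is equicontinuous. In the full case, the $3$-cycles link any two points, so $G_\alpha$ is primitive on $\alpha$ by Lemma~\ref{le:linked}.
\end{proof}

\begin{rem}
We do not know whether Theorem~\ref{th:dichotomy} holds for all primitive Rubin groups of homeomorphisms of $X$.
\end{rem}

\section{Locally branch groups}\label{se:branch}

Let $G$ be a locally branch group. Fix a compact open subgroup $U$ and identify it with an open subgroup of a profinite branch group. Let $X$ be the boundary of the rooted tree, with its uniform measure $\mu$. Every open subgroup $V$ of $U$ has finitely many orbits on $X$, and $\prod_{\alpha\in\Pa}V_\alpha$ is open for every partition $\Pa$. In particular, $V$ is a Rubin group.

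\subsection{The canonical ball structure}

Rubin's theorem states that every isomorphism between two Rubin groups on Cantor spaces is induced by a homeomorphism \cite{Rub89,BEM}. Commensurators of branch groups were realized on the boundary in \cite{Rov02}. What we need in addition is that they act by almost automorphisms. Recall that the \emph{quasi-centre} consists of the elements with open centralizer.

\begin{prop}\label{pr:canonical}
The action of $U$ on $X$ extends to a continuous action of $G$. Its kernel is the quasi-centre of $G$, which is discrete. There is a ball structure $\B$ on $X$ such that $U\le\Aut(\B)$ and $G$ acts by elements of $\AAut(\B)$.
\end{prop}
\begin{proof}
Let $g\in G$ and put $V=U\cap g^{-1}Ug$. By Rubin's theorem, conjugation $V\to gVg^{-1}$ is induced by a homeomorphism of $X$. By Observation~\ref{obs}(iii), this homeomorphism is determined by its effect on any open subgroup of $V$. We thus obtain an action extending that of $U$, whose kernel is the quasi-centre. This kernel meets $U$ trivially.

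For $\varepsilon>0$, let $U^\varepsilon$ be generated by the elements of $U$ whose set of moved points has measure at most $\varepsilon$. It is normal in $U$. It is open, since it contains $\prod_{\alpha\in\Pa}U_\alpha$ for every fine partition $\Pa$. It fixes every vertex of the rooted tree whose shadow has measure greater than $\varepsilon$. So the groups $U^\varepsilon$ form a basis of identity neighbourhoods, and their orbits $B_\varepsilon(x)$ form a ball structure $\B$ preserved by $U$.

Both $\mu$ and $E\mapsto\mu(gE)$ are $V$-invariant measures. On each orbit $\alpha$ of $V$, they therefore differ by a constant factor $\lambda_\alpha>0$. Choose $\varepsilon_0$ such that
\[ U^{\varepsilon_0}\ \le\ V\cap gVg^{-1}\cap\prod_\alpha U_\alpha\cap\prod_\alpha U_{g\alpha}. \]
For a clopen set $\beta$, let $U^\varepsilon_\beta$ be generated by those generators of $U^\varepsilon$ that lie in $U_\beta$. If $\varepsilon\le\varepsilon_0$, then each generator of $U^\varepsilon$ is the product of its restrictions to the sets $\alpha$, and these restrictions are again generators. The same holds for the sets $g\alpha$. Hence
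\[ U^\varepsilon=\prod_\alpha U^\varepsilon_\alpha=\prod_\alpha U^\varepsilon_{g\alpha}. \]
If both $\varepsilon$ and $\lambda_\alpha\varepsilon$ are at most $\varepsilon_0$, then $gU^\varepsilon_\alpha g^{-1}=U^{\lambda_\alpha\varepsilon}_{g\alpha}$. Consequently,
\[ gB_\varepsilon(x)=B_{\lambda_\alpha\varepsilon}(gx)\qquad\text{for all $x\in\alpha$ and all small $\varepsilon$.} \]
So $g$ is regular on all but finitely many balls.
\end{proof}

\subsection{Open subgroups}

For the last assertion of the Main Theorem we use \cite[Theorems~1.2 and~1.7]{GR25}. Let $G$ be a t.d.l.c.\ group acting faithfully and minimally on $X$, with $\prod_{\alpha\in\Pa}G_\alpha$ open for every partition $\Pa$. Then $\F(G)$ has a group topology in which $G$ is open. If the closure of $\A(G)$ is compactly generated, then $\A(G)$ is open.

\begin{proof}[Proof of the Main Theorem]
We use the action of Proposition~\ref{pr:canonical}.

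(i) The group $K=H\cap U$ is a Rubin subgroup of $\Aut(\B)$. Apply Lemma~\ref{le:pieces} to $H$, and then apply Theorem~\ref{th:dichotomy} to the group induced on each $X_i$ with $i\ge1$.

(ii) Let $G$ be topologically simple. Its quasi-centre is a discrete normal subgroup, so it is trivial. Suppose that a proper non-empty clopen set $\alpha$ has a finite orbit. Its stabilizer is open of finite index, so it equals $G$. Then $G_\alpha$ is a proper non-trivial closed normal subgroup, a contradiction. So $G$ is primitive and Theorem~\ref{th:dichotomy} applies.

In the tree case, the action on the tree is continuous because stabilizers of clopen sets are open. The orbits of $G$ on pairs of distinct points are open and dense, so there is only one.

In the full case, $G^0$ is open and normal, so $G^0=G$. The normal subgroup $\A(G)$ is non-trivial, hence dense. If $G$ is compactly generated, then $\A(G)$ is open by the result just quoted, so it equals $G$.
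\end{proof}

\section{Two applications of the main theorem}\label{se:appl}

\subsection{Neretin's groups}

Let $d,k\ge2$. Let $T_{d,k}$ be the rooted tree in which the root has $k$ children and every other vertex has $d$ children. Put $X=\partial T_{d,k}$, with its usual balls. Neretin's group $N=N_{d,k}$ is the group of almost automorphisms, with $\Aut(T_{d,k})$ as a compact open subgroup. For a ball $B\ne X$, write $\ell(B)$ for its level and $\Aut(B)$ for its rigid stabilizer in $\Aut(T_{d,k})$. The formula
\[ c(g,x)=\ell(gB)-\ell(B),\qquad B\ni x\text{ small}, \]
defines a cocycle $N\times X\to\Z$.

\begin{defn}
\begin{enumerate}[(i)]
\item If $X$ is identified with the boundary of a tree $\T$, let $M(\T)=N\cap\Aut(\T)$.
\item For $n\ge0$ and a locally constant map $f\colon X\to\Z/n\Z$, put
\[ e(g,x)=c(g,x)-f(gx)+f(x)\in\Z/n\Z. \]
Let $P(n,f)$ be the group of $g\in N$ for which $e(g,\cdot)$ is constant, and let $N(n,f)$ be the subgroup for which it is zero.
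\end{enumerate}
\end{defn}

An element of $P(0,f)$ multiplies the finite measure $d^f\mu$ by $d^{-e}$, so $P(0,f)=N(0,f)$. Thus $N(n,f)$ always has finite index in $P(n,f)$.

\begin{thm}\label{th:neretin}
Let $H$ be an open subgroup of $N_{d,k}$ that leaves no non-trivial partition of $X$ invariant. Then one of the following holds.
\begin{enumerate}[\rm (i)]
\item $H$ has index at most $2$ in $M(\T)$, where $\T$ is a $(d^a+1,d^b+1)$-semiregular tree with boundary $X$, for some $a,b\ge1$.
\item $H$ has finite index in some $P(n,f)$.
\end{enumerate}
\end{thm}

This also describes the pieces $X_1,\dots,X_m$ of an arbitrary open subgroup, since each of them is the boundary of some $T_{d,k'}$.

We first note that every block of $\Aut(B)$ in $B$ with more than one point is a ball. Indeed, by Lemma~\ref{le:block} it is a union of children of the smallest ball containing it, and $\Sym(d)$ is primitive.

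\begin{lem}\label{le:levels}
Let $\Aut(B)\le L\le N_B$ and suppose that $c$ vanishes on $L$. Call a level \emph{invariant} if $L$ permutes the balls of that level in $B$. Then $L$ contains every $g\in N_B$ with $c(g,\cdot)=0$ that permutes the balls of each invariant level.
\end{lem}
\begin{proof}
Let $Q$ be a permutation group on the balls of level $j$ in $B$ that contains the image of $\Aut(B)$. We show by induction on $j$ that $Q$ is the full stabilizer of the levels that it preserves. Let $j>\ell(B)$. The group $Q$ contains the transpositions of siblings. All its transpositions together generate the product of the symmetric groups on the classes of a $Q$-invariant partition. These classes are blocks for $\Aut(B)$, so they are the balls of some level $j'<j$. Hence $Q$ is the full preimage of its action on level $j'$, and induction applies.

Now $L$ is the increasing union of its subgroups $L_j$ of elements that permute the balls of level $j$ and are regular on them. Each $L_j$ is the full preimage of a group $Q$ as above. Let $g$ be as in the statement, and regular from level $i$ on. For large $j$, every level less than $i$ that is preserved by $L_j$ is preserved by $L$. Then $g\in L_j$.
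\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:neretin}]
The group $H$ is primitive, so Theorem~\ref{th:dichotomy} applies.

\emph{Suppose that $H$ is of tree type}, with tree $\T$. By \cite[Lemma~3.1.1]{BM00}, $H$ is transitive on unoriented edges, and each vertex stabilizer is $2$-transitive on the neighbours of the vertex. Fix a vertex $o$, and let $S_v$ be the set of ends lying beyond a vertex $v$ as seen from $o$. For every small ball $B$, the group $\Aut(B)$ lies in $H$ and fixes $o$.

Let $v$ be far from $o$. Then $S_v$ is a block for one of these groups, so it is a ball. The sets $S_w$, for $w$ a child of $v$, are permuted by $\Aut(S_v)$. So they are all the balls in $S_v$ of some fixed level. This shows that the valencies have the stated form.

Put $S=S_v$ and $M=M(\T)$. The group $M_S$ preserves the levels occupied by the sets $S_w\subset S$, so $c$ vanishes on it. We claim that $H_S$ preserves no other level. Let $S_w\subset S$. The group $\Aut(S_w)$ contains an involution that exchanges the sets of two children of $w$ and fixes everything else. By $2$-transitivity, $H$ contains such an involution for any two children of $w$. Choose two children whose sets lie in different balls of level $\ell(S_w)+1$. The corresponding involution preserves no level strictly between that of $S_w$ and that of its children. This proves the claim, and Lemma~\ref{le:levels} gives $M_S\le H$.

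The boundary of every half-tree is an $H$-translate of such a set $S$. The fixator of an edge in $M$ is the product of the rigid stabilizers of its two sides, so it lies in $H$. As $H$ is transitive on edges, $[M:H]\le2$.

\emph{Suppose that $H$ is of full type.} The group $H^0$ is open and acts minimally, so it is transitive. Fix $x_0\in X$ and let $n\Z$ be the image of its stabilizer in $H^0$ under $c(\cdot,x_0)$. Define $f(hx_0)=c(h,x_0)\bmod n$ for $h\in H^0$. The map $f$ is locally constant, because $c$ vanishes on an open subgroup. By construction, $H^0\le N(n,f)$. For $g\in H$ and $h\in H^0$, normality of $H^0$ gives $e(g,hx)=e(gh,x)=e(g,x)$. Hence $H\le P(n,f)$.

Let $g\in N(n,f)$ and $x\in X$. There is $h\in H^0$ with $hx=gx$ and $c(h,x)=c(g,x)$. Near $x$, the element $h^{-1}g$ agrees with an element of $\Aut(B)\le H^0$ for a small ball $B$. So $N(n,f)$ and $H^0$ have the same germs, and therefore $\A(N(n,f))\le H$.

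Order the children of each vertex, and let $V$ be the group of locally order-preserving elements of $N(n,f)$. It is dense in $N(n,f)$. If $n=0$, then $V$ is an increasing union of finite symmetric groups, acting on the partitions into balls $B$ with $\ell(B)-f(B)$ constant. If $n\ge1$, then $V$ is the Higman--Thompson group of the $d^n$-ary forest of small balls with $\ell(B)\equiv f(B)\bmod n$. In both cases the derived group $V'$ is simple and has index at most $2$ in $V$; for $n\ge1$ this is due to Higman \cite{Hig74}.

The group $V'$ contains $3$-cycles, so it meets the normal subgroup $\A(N(n,f))$ non-trivially. Hence $V'\le H$. Since $H$ is open and $V$ is dense, $H\cap N(n,f)$ has index at most $2$ in $N(n,f)$. This gives (ii).
\end{proof}

\begin{coro}\label{co:local}
A topologically simple t.d.l.c.\ group that is locally isomorphic to the automorphism group of the $(d+1)$-regular tree is isomorphic to an open subgroup of finite index in one of the subgroups $M(\T)$ or $P(n,f)$ of $N_{d,2}$. There are only countably many such groups up to isomorphism.
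\end{coro}
\begin{proof}
In Proposition~\ref{pr:canonical}, we may take for $U$ the product of the groups $\Aut(B)$ over some level of $T_{d,2}$. The orbits of $U^\varepsilon$ are blocks, so they are ordinary balls. Every small ordinary ball $B$ occurs, for $\varepsilon=\mu(B)$. So the group is an open subgroup of $N_{d,2}$, as was also observed in \cite{CDM11}. It is primitive by the proof of the Main Theorem, and Theorem~\ref{th:neretin} applies.

There are countably many pairs $(n,f)$. The proof above shows that $\T$ is determined by finitely many clopen sets and the integers $a,b$, so there are countably many trees as well. Finally, a topological group has at most one infinite topologically simple open subgroup of finite index, since such a subgroup lies in every open subgroup of finite index.
\end{proof}

\subsection{Noetherian groups}

A topological group is \emph{Noetherian} if its open subgroups satisfy the ascending chain condition. De Medts and Silva \cite{DMS19} deduced this property from the action on a right-angled building. For locally branch groups, we can go in the opposite direction.

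\begin{prop}
A Noetherian, topologically simple, locally branch group acts faithfully and continuously on a locally finite tree, $2$-transitively on its ends.
\end{prop}
\begin{proof}
Suppose that $G$ is in case (b) of the Main Theorem. Let $U$ and $\mu$ be as in Section~\ref{se:branch}, and let $H$ be the open subgroup of elements preserving $\mu$. It contains $\A(U)$, which is primitive on each orbit of $U$ by Lemma~\ref{le:linked}. So $H$ is not equicontinuous.

On the other hand, $H$ contains no contraction. By Lemma~\ref{le:elliptic}, each subgroup $\langle U,S\rangle$ with $S\subset H$ finite is equicontinuous, and is therefore proper in $H$. Adding one element at a time, we obtain an infinite strictly ascending chain of open subgroups.
\end{proof}

\end{document}
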